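\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Pl}{\mathcal{P}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\allowdisplaybreaks

\title{The optimal Ricci pinching constant in dimensions four to ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a complete $n$-manifold with $\Ric\ge\epsilon\Scal g\ge0$. For $4\le n\le10$ we prove that this condition forces $M$ to be compact or Ricci-flat if and only if $\epsilon\ge\frac1{2(n-1)}$, the value at which it says that the Schouten tensor is nonnegative. For every smaller $\epsilon$ we construct noncompact examples with positive scalar curvature, and these exist in all dimensions $n\ge4$.
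\end{abstract}

\maketitle

\section{Introduction}

A connected Riemannian manifold $(M,g)$ of dimension $n$ is called $\epsilon$-\emph{pinched} if
\[
\Ric\ge\epsilon\Scal g\ge0 .
\]
By Schur's lemma and the Bonnet--Myers theorem, a complete $\frac1n$-pinched manifold with $n\ge3$ is compact or Ricci-flat. Hamilton conjectured that for $n=3$ any $\epsilon>0$ is enough \cite[Conjecture 3.39]{CLN}. After the work of Chen and Zhu \cite{CZ} and of Lott \cite{Lott}, this was proved by Deruelle, Schulze and Simon \cite{DSS} and by Lee and Topping \cite{LT}. The same question in higher dimensions was raised by Ni \cite[Remark 3.1]{Ni05}; see also \cite{Lott,Ni25}. There are affirmative results when the whole curvature tensor is pinched in the PIC1 sense \cite{DLSST}, and for K\"ahler metrics \cite{DJ,LN,Yin}. The result closest to ours is due to Deng and Ji \cite[Remark 3.1]{DJ}, who show that a complete $\epsilon$-pinched four-manifold is compact or Ricci-flat if $\epsilon>\frac16$.

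Here we find the exact set of constants $\epsilon$ for which the conclusion holds, in each dimension from four to ten. In dimension four the constant $\frac16$ cannot be lowered, and it is itself allowed. We use the following symbols.
\begin{center}
\begin{tabular}{ll}
$P$ & Schouten tensor, $P=\frac1{n-2}\bigl(\Ric-\frac{\Scal}{2(n-1)}g\bigr)$.\\[2pt]
$\sigma$ & its trace, $\sigma=\frac{\Scal}{2(n-1)}$.\\[2pt]
$G$ & the tensor $\sigma g-P$.
\end{tabular}
\end{center}

\begin{teo}\label{Main}
Let $n\ge4$ and $\epsilon>0$.
\begin{enumerate}
\item[(a)] If $n\le10$ and $\epsilon\ge\frac1{2(n-1)}$, every complete $\epsilon$-pinched $n$-manifold is compact or Ricci-flat.
\item[(b)] If $\epsilon<\frac1{2(n-1)}$, there is a complete, noncompact, $\epsilon$-pinched $n$-manifold with $\Scal>0$ everywhere. It has bounded curvature and at most quadratic volume growth.
\end{enumerate}
\end{teo}

No bound on the curvature or on the volume is assumed in (a). Applying (a) to the universal cover we get the following.

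\begin{cor}
A complete connected manifold of dimension $4\le n\le10$ whose Schouten tensor is nonnegative and not identically zero is compact and has finite fundamental group.
\end{cor}

We do not know whether (a) holds for $n\ge11$. The dimension enters through the sign of the discriminant \eqref{Discriminant}.

The starting point of (a) is the idea used by Gioffr\`e \cite{Gio} for nearly umbilical convex hypersurfaces. There the contracted Codazzi equation is read as a linear equation in divergence form, which ties the trace of the second fundamental form to its traceless part. It yields an integral estimate whose error terms are then absorbed. The contracted Bianchi identity
\begin{equation}\label{Bianchi}
\divv P=d\sigma,\qquad\text{that is,}\qquad \divv G=0,
\end{equation}
is the same equation for $P$, and the condition $P\ge0$ takes the place of convexity. We pair \eqref{Bianchi} with Bochner's formula, as was done by De Lellis and Topping \cite{DLT} and in \cite{DJ}. We also insert a weight, in the manner of Obata \cite{Ob} and of Gidas and Spruck \cite{GS}.

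The proof has three parts. In the first we estimate the positive solutions of $-\Delta W=a\sigma W$ in terms of $\nabla a$. In the second we apply this estimate to eigenfunctions, and obtain a Hardy inequality and a lower bound for the volume growth. A slightly superlinear equation then gives (a). In the third we perform many surgeries on the end of a Ricci-flat manifold found by Myers \cite{My} and by Korotkin and Nicolai \cite{KN}, after which a pinched end can be attached. This gives (b). Surgery along circles under Ricci curvature bounds goes back to Sha and Yang \cite{SY}, and the use of the Schwarzschild metric for it to Anderson \cite{An}.

\subsection*{Notation}
We also adopt these conventions.
\begin{center}
\begin{tabular}{ll}
$B_r$, $|B_r|$ & ball of radius $r$ about a fixed point $o$, and its volume.\\
$x\lesssim y$ & $x\le Cy$, with $C$ depending only on $(M,g)$, $o$ and $\phi_0$ below.\\
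$e_1$, $e_2$ & first two elementary symmetric functions on $\R^{n-1}$.\\
$\Co$ & the open cone $\{k\in\R^{n-1}: e_1(k)>0,\ e_2(k)>0\}$.\\
$\one$ & the vector $(1,\dots,1)\in\R^{n-1}$.
\end{tabular}
\end{center}
The proofs of (a) and (b) are independent, and some letters are reused between them.

\section{Proof of the main theorem}

We first fix the setting for (a). Arguing by contradiction, we assume that $M$ is complete and noncompact, that $4\le n\le10$, that $P\ge0$, and that $\sigma(o)>0$ at some point $o$. Since $\Ric=(n-2)P+\sigma g$, we have
\begin{equation}\label{Signs}
\Ric\ge\sigma g\ge0,\qquad |P|\le\sigma,\qquad 0\le G\le\sigma g .
\end{equation}
For $0<\gamma\le1$ and $s\ge0$ let
\[
f_\gamma(s)=\Bigl(\frac s{1+s}\Bigr)^\gamma,\qquad F_\gamma(s)=\int_0^s\tau f_\gamma(\tau)\,d\tau .
\]
Then $F_1\le F_\gamma\le\frac12s^2f_\gamma\le\frac12 s^2$. Choose $0\le\phi_0\in C_c^\infty(B_1)$ with $\int\sigma F_1(\phi_0)\ge1$, and put
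\[
\Lambda=1+\int|\nabla\phi_0|^2,\qquad \mu=1-\frac1{8\Lambda},\qquad
\kappa=\frac{(n+2)\mu+n-1}{2(n-1)},\qquad \omega=\frac1\kappa .
\]
From $\frac78\le\mu<1$ and $n\le10$ we get
\begin{equation}\label{Omega}
0<1-\omega<\frac3{2n+1}<\frac2n .
\end{equation}

Let $r\ge1$ and $\rho\ge8r$. A pair $(W,a)$ is $(r,\rho)$-\emph{admissible} if $a\in C_c^\infty(B_{2r})$, $0\le a\le\Lambda$, and $W\in H^1_0(B_\rho)$ is a smooth positive solution of
\[
-\Delta W=a\sigma W\qquad\text{in }B_\rho .
\]
For such a pair we set
\begin{gather*}
u=-\omega\log W,\qquad X=\nabla u,\qquad E=\nabla^2u-\omega aP,\\
w=\frac{r^2}{|B_r|}\int a\sigma W>0,\qquad \iota=\inf_{B_{4r}}W,\\
\En=\frac{r^4}{|B_r|}\int_{B_{4r}}W^\omega\bigl(|E|^2+|X|^4+\sigma|X|^2\bigr).
\end{gather*}
We call the radius $r$ \emph{regular} if $|B_s|\ge(s/r)^3|B_r|$ for all $s\ge r$. Throughout, $\chi\in C_c^\infty(B_{2r})$ and $\zeta\in C_c^\infty(B_{4r})$ are cutoffs with values in $[0,1]$ and gradients at most $4/r$, such that $\chi=1$ on $B_r$ and $\zeta=1$ on $B_{2r}$.

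\begin{prop}\label{Energy}
Every $(r,\rho)$-admissible pair satisfies
\begin{align}
\En&\lesssim\Bigl(\frac r\rho\Bigr)^{1/2}w^\omega+\frac{r^4}{|B_r|}\int\sigma W^\omega|\nabla a|^2,\label{Upper}\\
w^4&\lesssim\En\,\iota^{4-\omega},\label{Lower}\\
\fint_{B_{4r}}W^q&\lesssim\iota^q\qquad\text{for }0<q\le1+\tfrac2n .\label{Harnack}
\end{align}
If $\rho=8r$, or if $r$ is regular, then moreover $\iota\lesssim w$.
\end{prop}

\begin{prop}\label{Hardy}
In the setting above, $|B_r|\gtrsim r^4$ for $r\ge1$, and
\begin{equation}\label{HardyEq}
\int\sigma\phi^2\lesssim\int|\nabla\phi|^2\qquad\text{for all }\phi\in C_c^\infty(M).
\end{equation}
\end{prop}

For (b) we take any $n\ge4$ and $0<\epsilon<\frac1{2(n-1)}$, and we put
\[
\delta=\frac{1-2(n-1)\epsilon}{n-2}\in(0,\tfrac12).
\]
A symmetric $2$-tensor $S$ is $\delta$-\emph{positive} if $S+\delta(\tr_gS)g>0$. This condition depends only on the conformal class of $g$, and it implies $\tr_gS>0$. It defines an open convex cone which contains every nonzero $S\ge0$. Since
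\[
\Ric-\epsilon\Scal g=(n-2)(P+\delta\sigma g),
\]
we are looking for a metric whose Schouten tensor is $\delta$-positive.

\begin{prop}\label{Core}
There is a compact connected Riemannian $n$-manifold $\Omega$ with boundary that has the following properties.
\begin{enumerate}
\item[(i)] At each point, $P$ is either zero or $\delta$-positive.
\item[(ii)] A collar of $\partial\Omega$ is the product of an interval and an $(n-1)$-torus, with metric $dt^2+\sum_ie^{2\alpha_i(t)}dx_i^2$ and with $t$ increasing towards $\partial\Omega$. On the collar, $P$ is $\delta$-positive and $(d\alpha_i/dt)_i\in\Co$.
\end{enumerate}
\end{prop}

Granting these propositions and the formulas of Lemma \ref{Computations}, we prove the theorem.

\begin{proof}[Proof of Theorem \ref{Main} (a)]
The hypothesis gives $P\ge0$. So if $M$ is neither compact nor Ricci-flat, we are in the setting above. By Proposition \ref{Hardy}, $|B_s|/s^3\to\infty$. A minimum point of this function on any half-line $[s_0,\infty)$ is regular, so there are arbitrarily large regular radii. Take one, $r\ge8$, and let $\rho=r^2$. Let $0<\gamma\le\frac1{2n}$ be a constant to be chosen.

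Minimize $\int|\nabla\phi|^2$ among the $\phi\in H^1_0(B_\rho)$ with $\int\chi^2\sigma F_\gamma(|\phi|)=1$. A multiple $c\phi_0$ with $0<c\le1$ is a competitor. By Rellich's theorem there is a minimizer $W\ge0$, and $\int|\nabla W|^2\le\Lambda$. It solves
\[
-\Delta W=a\sigma W,\qquad a=\lambda\chi^2f_\gamma(W),
\]
for some $\lambda>0$, so it is positive and smooth. Testing the equation with $W$ gives $2\lambda\le\int|\nabla W|^2\le\Lambda$. Hence $(W,a)$ is admissible.

Since $r$ is regular we have $\iota\lesssim w$, and \eqref{Lower} gives
\begin{equation}\label{Small}
\iota^\omega\lesssim w^\omega\lesssim\En .
\end{equation}
Moreover $\iota\int a\sigma W\le\int a\sigma W^2\le\Lambda$. Therefore
\begin{equation}\label{IotaSmall}
\iota^2\lesssim\iota w\lesssim\frac{r^2}{|B_r|}\lesssim r^{-2}.
\end{equation}

From $sf_\gamma'(s)\le\gamma$ and $f_\gamma(s)\le s^\gamma$ we obtain
\[
|\nabla a|^2\lesssim\gamma^2|X|^2+r^{-2}W^{2\gamma}\qquad\text{on }B_{2r}.
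\]
In \eqref{Upper} the first of these terms contributes at most $C\gamma^2\En$, with $C$ independent of $\gamma$ and $r$. We fix $\gamma$ so small that it can be absorbed. For the second term we use \eqref{HardyEq} with $\phi=\zeta W^{\omega/2+\gamma}$, then the Cauchy--Schwarz inequality and \eqref{Harnack}:
\begin{align*}
\frac{r^2}{|B_r|}\int_{B_{2r}}\sigma W^{\omega+2\gamma}
&\lesssim\fint_{B_{4r}}W^{\omega+2\gamma}\bigl(r^2|X|^2+1\bigr)\\
&\lesssim\En^{1/2}\iota^{\omega/2+2\gamma}+\iota^{\omega+2\gamma}.
\end{align*}
Inserting \eqref{Small} and \eqref{IotaSmall}, we arrive at
\[
\En\lesssim\bigl(r^{-1/2}+r^{-2\gamma}\bigr)\En .
\]
Since $0<\En<\infty$, this is false for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main} (b)]
We attach an end to $\Omega$. On the collar put $V=\exp\sum_i\alpha_i$ and $d\tau=dt/V$. Let a prime denote $d/d\tau$, and let $k=\alpha'$, so that $k\in\Co$. By Lemma \ref{Computations}(ii), the inequality $\Ric>\epsilon\Scal g$ means that $-k'$ belongs to
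\[
\mathcal A(k)=\bigl\{\xi\in\R^{n-1}:\ D=\diag\bigl(\xi,\,e_1(\xi)+2e_2(k)\bigr)\text{ satisfies }D>\epsilon(\tr D)I\bigr\}.
\]
This set is convex, and the condition $\xi\in\mathcal A(k)$ is open in $(\xi,k)$. As $\epsilon<\frac1{2(n-1)}$, we can choose $K>0$ with $K>\epsilon(2(n-1)K+2)$. Then $Ke_2(k)\one\in\mathcal A(k)$ for every $k\in\Co$.

Let $\xi^0(\tau)$ be the value of $-k'$ on the collar, and let $\tau_0$ be an interior value of $\tau$. We keep the metric for $\tau\le\tau_0$ and continue it by solving
\[
-k'=(1-\theta)\,\xi^0+\theta\,Ke_2(k)\one .
\]
Here $\theta(\tau)\in[0,1]$ is smooth, vanishes near $\tau_0$, and equals $1$ for $\tau\ge\tau_1$. If $\tau_1-\tau_0$ is small, convexity and openness give $k\in\Co$ and $-k'\in\mathcal A(k)$ on $[\tau_0,\tau_1]$.

For $\tau\ge\tau_1$ we have $k=k(\tau_1)-y\one$ with $y'=Ke_2(k)$. The zeros of $e_2$ are stationary points of this equation, so $e_2(k)$ stays positive. So does $e_1(k)$, because $e_1^2=|k|^2+2e_2$. Thus $y$ is increasing and bounded, the solution exists for all $\tau$, and $k$ is bounded and stays in $\Co$. Since $dV/dt=e_1(k)$ is positive and bounded, $t=\int V\,d\tau$ tends to infinity and $V$ grows at most linearly in $t$. The resulting manifold $(M,g)$ is therefore complete, with at most quadratic volume growth. Its curvature is $O(V^{-2})$, hence bounded.

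The tensor $P$ is now $\delta$-positive outside a compact set $Q$, and it is zero or $\delta$-positive on $Q$. Take a Morse function on a connected compact domain whose interior contains $Q$, and move its finitely many critical points off $Q$ by a diffeomorphism. This gives a function $\phi$ with $d\phi\ne0$ on $Q$. For large $\beta$ the tensor
\[
\nabla^2e^{\beta\phi}=\beta^2e^{\beta\phi}\bigl(d\phi\otimes d\phi+\beta^{-1}\nabla^2\phi\bigr)
\]
is $\delta$-positive near $Q$. Let $v\in C_c^\infty(M)$ agree with $e^{\beta\phi}$ near $Q$. By Lemma \ref{Computations}(i), the Schouten tensor of $e^{-2\eta v}g$ is $P+\eta(\nabla^2v+O(\eta))$. For small $\eta>0$ it is $\delta$-positive everywhere.
\end{proof}

\section{Proofs of the propositions}

We collect in one lemma the formulas that we need, and verify them in \S\ref{Last}.

\begin{lemma}\label{Computations}
The following identities hold.
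\begin{enumerate}
\item[(i)] The Schouten tensor of $e^{-2v}g$ is $P+\nabla^2v+dv\otimes dv-\frac12|dv|^2g$.

\item[(ii)] Let $g=V^2d\tau^2+\sum_ie^{2\alpha_i(\tau)}dx_i^2$ with $V=\exp\sum_i\alpha_i$, and let $k=\alpha'$. In the orthonormal frame along $x_1,\dots,x_{n-1},\tau$,
\[
V^2\Ric=\diag\bigl(-k',\,-e_1(k')+2e_2(k)\bigr),\qquad V^2|\mathrm{Rm}|\le C(n)(|k|^2+|k'|).
\]

\item[(iii)] Let $g_0=g_3+dz^2+g'$ be a product of flat metrics, where $g_3$ is three-dimensional. Let $\Pl h$ be the derivative at $\eta=0$ of the Schouten tensor of $g_0+2\eta h$. Then $\Pl$ is a homogeneous second order operator with constant coefficients, and $\Pl(-vg_0)=\nabla^2v$. If $v$ is a harmonic function of the first factor, then $\Pl\bigl(v(g_3-dz^2)\bigr)=0$.

\item[(iv)] Let $\mu,\kappa$ be real numbers and let $u,b$ be smooth functions. Put $X=\nabla u$ and $E=\nabla^2u-bP$, and suppose that $\tr E=\kappa|X|^2$. Then the vector field
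\[
Z=e^{-u}\bigl(EX+b\,GX+(\mu-\kappa)|X|^2X\bigr)
\]
satisfies
\begin{equation}\label{Identity}
\begin{split}
e^u\divv Z={}&|E|^2+(2\mu-1)E(X,X)+\bigl((1+\mu)\kappa-\kappa^2-\mu\bigr)|X|^4\\
&+b^2(\sigma^2-|P|^2)+(2\mu+1)bP(X,X)\\
&+\Ric(X,X)-(1-\mu)b\sigma|X|^2+2G(X,\nabla b).
\end{split}
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{Proof of Proposition \ref{Energy}}
The proposition rests on two lemmas about an admissible pair. The equation for $W$ reads $\Delta u=\omega a\sigma+\kappa|X|^2$. So Lemma \ref{Computations}(iv) applies with $b=\omega a$, and $e^{-u}=W^\omega$.

\begin{lemma}\label{Pointwise}
There is $c=c(n,\Lambda)>0$ such that
\[
\divv Z\ge cW^\omega\bigl(|E|^2+|X|^4+\sigma|X|^2\bigr)-4\sigma W^\omega|\nabla a|^2 .
\]
\end{lemma}

\begin{lemma}\label{Mass}
We have $\int_{B_\rho}W\lesssim\rho^2\int a\sigma W$. If $r$ is regular, then also $\int_{B_{4r}}W\lesssim r^2\int a\sigma W$.
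\end{lemma}

\begin{proof}[Proof of Proposition \ref{Energy}]
Let $\eta\in C_c^\infty(B_\rho)$ be a cutoff with $\eta=1$ on $B_{\rho/2}$ and $|\nabla\eta|\lesssim1/\rho$. On the support of $\nabla\eta$ we have $a=0$, and so $|Z|\lesssim W^\omega(|E|+|X|^2)|X|$ there. We multiply the inequality of Lemma \ref{Pointwise} by $\eta^4$ and integrate by parts. By Young's inequality,
\[
4\eta^3|Z||\nabla\eta|\le\tfrac c2\eta^4W^\omega\bigl(|E|^2+|X|^4\bigr)+CW^\omega|\nabla\eta|^4 .
\]
It follows that
\[
\En\lesssim\frac{r^4}{|B_r|}\Bigl(\rho^{-4}\int_{B_\rho}W^\omega+\int\sigma W^\omega|\nabla a|^2\Bigr).
\]
H\"older's inequality, Lemma \ref{Mass} and the Bishop--Gromov inequality bound the first term by a constant times
\[
\Bigl(\frac r\rho\Bigr)^{4-2\omega}\Bigl(\frac{|B_\rho|}{|B_r|}\Bigr)^{1-\omega}w^\omega
\le\Bigl(\frac r\rho\Bigr)^{2-(n-2)(1-\omega)}w^\omega .
\]
The last exponent exceeds $\frac12$ by \eqref{Omega}. This proves \eqref{Upper}.

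Estimate \eqref{Harnack} is the weak Harnack inequality. It states that if $\Ric\ge0$ and $W>0$ is superharmonic in $B_{8r}$, then $(\fint_{B_{4r}}W^q)^{1/q}\le C(n,q)\inf_{B_{4r}}W$ for $0<q<\frac n{n-2}$. It follows by Moser's iteration from the scale-invariant Sobolev and Poincar\'e inequalities; see \cite{SC}. We use it with $q=1+\frac2n$, and smaller exponents follow from H\"older's inequality.

Next, $\nabla W=-\kappa WX$, and so
\[
\int a\sigma W=\int\langle\nabla W,\nabla\zeta\rangle
\lesssim\frac1r\Bigl(\int_{B_{4r}}W^\omega|X|^4\Bigr)^{1/4}\Bigl(\int_{B_{4r}}W^{(4-\omega)/3}\Bigr)^{3/4}.
\]
By \eqref{Omega} we may apply \eqref{Harnack} with $q=(4-\omega)/3$, and \eqref{Lower} follows. The last assertion follows from $\iota\le\fint_{B_{4r}}W$ and Lemma \ref{Mass}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Pointwise}]
We examine the three lines of \eqref{Identity}. The second is nonnegative by \eqref{Signs} and $P\ge0$. For the third, we have $(1-\mu)b\le\frac18$ and
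\[
2|G(X,\nabla b)|\le\tfrac14\sigma|X|^2+4\sigma|\nabla a|^2 .
\]
Since $\Ric\ge\sigma g$, the third line is at least $\frac58\sigma|X|^2-4\sigma|\nabla a|^2$.

For the first line, write $E=\mathring E+\frac\kappa n|X|^2g$ with $\mathring E$ traceless, and recall that $|\mathring E(X,X)|\le\sqrt{\frac{n-1}n}\,|\mathring E||X|^2$. The first line is then at least
\begin{equation}\label{Form}
|\mathring E|^2-(2\mu-1)\sqrt{\tfrac{n-1}n}\,|\mathring E||X|^2+c_1|X|^4,
\end{equation}
where, by the choice of $\kappa$,
\[
c_1=-\frac{n-1}n\kappa^2+\frac{(n+2)\mu+n-1}n\kappa-\mu=\frac{((n+2)\mu+n-1)^2}{4n(n-1)}-\mu .
\]
Factoring a difference of squares, we find
\begin{equation}\label{Discriminant}
c_1-\frac{(n-1)(2\mu-1)^2}{4n}=\frac{\mu\,\bigl(2(n-1)-3(n-4)\mu\bigr)}{4(n-1)} .
\end{equation}
This is positive because $0<\mu<1$ and $n\le10$. Hence \eqref{Form} is a positive definite quadratic form in $(|\mathring E|,|X|^2)$, and it controls $|E|^2+|X|^4$.
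\end{proof}

\begin{proof}[Proof of Lemma \ref{Mass}]
As $M$ is noncompact, there is a point at distance $2\rho$ from $o$. Let $d$ be the distance from it, so that $\rho<d<3\rho$ on $B_\rho$. Laplacian comparison gives $\Delta d^{-n}\ge2nd^{-n-2}$ in the sense of distributions. The solution $\xi\in H^1_0(B_\rho)$ of $-\Delta\xi=1$ therefore satisfies
\[
0\le\xi\le(3\rho)^{n+2}(\rho^{-n}-d^{-n})\le3^{n+2}\rho^2 .
\]
Since $\int_{B_\rho}W=\int a\sigma W\xi$, the first claim follows.

Suppose now that $r$ is regular. Then $\int_1^\infty s|B_s|^{-1}ds<\infty$. By \cite[Theorem 5.2]{LY}, $M$ has a minimal positive Green's function $\mathcal G$, and
\[
\mathcal G(x,y)\le C(n)\int_{d(x,y)}^\infty\frac{s\,ds}{|B_s(y)|}.
\]
For $y\in B_{2r}$, Fubini's theorem gives
\[
\int_{B_{4r}}\mathcal G(x,y)\,dx\lesssim\int_0^{4r}s\,ds+|B_{4r}|\int_{4r}^\infty\frac{s\,ds}{|B_{s/2}|}\lesssim r^2 .
\]
By the maximum principle $W(x)\le\int\mathcal G(x,y)(a\sigma W)(y)\,dy$, and the second claim follows.
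\end{proof}

\subsection{Proof of Proposition \ref{Hardy}}
Fix $r\ge1$ and let
\[
\lambda=\min\Bigl\{\int|\nabla\phi|^2:\ \phi\in H^1_0(B_{8r}),\ \int\chi^2\sigma\phi^2=1\Bigr\}.
\]
Comparison with $\phi_0$ gives $0<\lambda\le\Lambda$. A positive minimizer $W$ and the function $a=\lambda\chi^2$ form an $(r,8r)$-admissible pair.

We have $|\nabla a|^2\lesssim r^{-2}a$, and $W^\omega\le\iota^{\omega-1}W$ on $B_{2r}$. So \eqref{Upper} and $\iota\lesssim w$ give $\En\lesssim w\iota^{\omega-1}$. Then \eqref{Lower} gives $w^3\lesssim\iota^3$. In summary,
\begin{equation}\label{Comparable}
\iota\lesssim w\lesssim\iota,\qquad\En\lesssim w^\omega .
\end{equation}

\subsubsection{Lower bound for $\lambda$}
We show that $\lambda\gtrsim1$, uniformly in $r$. Since $\chi=1$ on $B_r$ and $r$ is arbitrary, this implies \eqref{HardyEq}.

The estimates \eqref{Harnack} and \eqref{Comparable} are invariant when the metric, the measure or $W$ is multiplied by a constant. In this step we may thus compute as if $r=1$, $|B_1|=1$ and $w=\int a\sigma W=1$. Then $\En\lesssim1$. By \eqref{Omega}, \eqref{Harnack} and the Cauchy--Schwarz inequality,
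\begin{equation}\label{LOne}
\int_{B_4}\bigl(W^{2-\omega}+W^{(3-\omega)/2}\bigr)\lesssim1,\qquad\int_{B_4}W\bigl(|E|+|X|^2\bigr)\lesssim1 .
\end{equation}

Let $0<q<1$. Choose $y_q>0$ and a smooth function $\theta\colon[0,\infty)\to[0,1]$ such that $\theta=1$ on $[0,y_q]$, $\theta=0$ on $[q^2,\infty)$, and $y|\theta'(y)|\le q$. We evaluate $\theta$ at $y=W^{\omega-1}|X|^2$. Observe that $\divv(WX)=\omega a\sigma W$, and that
\begin{align*}
|\langle\nabla y,X\rangle|&=W^{\omega-1}\bigl|2\nabla^2u(X,X)+(\kappa-1)|X|^4\bigr|\\
&\le y\bigl(2\omega a\sigma+2|E|+(\kappa-1)|X|^2\bigr).
\end{align*}
Consequently
\begin{gather*}
\divv(\theta WX)\ge\omega\theta a\sigma W-qW\bigl(2\omega a\sigma+2|E|+(\kappa-1)|X|^2\bigr),\\
|\theta WX|\le qW^{(3-\omega)/2}.
\end{gather*}
We integrate against $\zeta$ and use \eqref{LOne} to get $\int\theta a\sigma W\lesssim q$. On the other hand $1-\theta\le y/y_q$, so
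\[
\int(1-\theta)a\sigma W\le\frac\lambda{y_q}\int_{B_2}\sigma W^\omega|X|^2\le\frac{\lambda\En}{y_q}.
\]
Adding the two estimates gives $1\lesssim q+\lambda/y_q$. We fix $q$ small and conclude that $\lambda\gtrsim1$.

\subsubsection{Volume growth}
We return to the original scale. On $B_1$ we have $\divv X\ge\omega\lambda\sigma$. Testing with $\phi_0$ gives
\[
\int|X||\nabla\phi_0|\ge\omega\lambda\int\sigma\phi_0\gtrsim1,
\]
and hence $\int_{B_1}|X|^4\gtrsim1$. By \eqref{Comparable},
\[
\frac{r^4}{|B_r|}\iota^\omega\lesssim\En\lesssim\iota^\omega .
\]
Thus $|B_r|\gtrsim r^4$. \qed

\subsection{Proof of Proposition \ref{Core}}
We use the Riemannian form of the solution of \cite{My,KN}, as constructed in \cite[Theorems 2(i) and 4, and \S4.1]{KRWY}. It is a smooth, complete, Ricci-flat four-manifold $(M_*,g_*)$. Outside a compact set it is the product of a half-line and a three-torus, with
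\[
g_*=e^{2\alpha}(d\rho^2+dx^2)+e^{u_1}d\phi_1^2+e^{u_2}d\phi_2^2 .
\]
Here $x,\phi_1,\phi_2$ are periodic. The functions $u_i(\rho,x)$ are axisymmetric harmonic functions on $\R^3$, with $u_i=\log\rho+c_i+O(e^{-c\rho})$ as $\rho\to\infty$, and
\[
\alpha_\rho=\frac\rho8\sum_i(u_{i,\rho}^2-u_{i,x}^2)-\frac1{2\rho},\qquad
\alpha_x=\frac\rho4\sum_iu_{i,\rho}u_{i,x}.
\]
By interior estimates, the derivatives of the errors in $u_i$ also decay exponentially. Hence $\alpha+\frac14\log\rho$ tends to a constant exponentially fast. Taking for $t$ a suitable multiple of $\rho^{3/4}$, and rescaling $x$, we obtain
\begin{equation}\label{Kasner}
g_*=dt^2+t^{4/3}g_T+t^{-2/3}dx^2+O(e^{-t})
\end{equation}
with all derivatives. Here $(T,g_T)$ is a flat rectangular two-torus, of area $|T|$, and $x\in\R/\ell\mathbb Z$ for some $\ell>0$.

The principal curvatures of the cross-sections in \eqref{Kasner} are asymptotically proportional to $(2,2,-1)$, and $e_2$ vanishes on this vector. A layer of surgeries along the shrinking circle will change it to approximately $(\frac12,\frac12,\frac12)$. We first do this to first order.

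\subsubsection{The linear problem}
Let $N=T\times\R$ with the metric $g_3=g_T+ds^2$. Let $p$ be a point of $N$ with $s=0$, and let $r$ be the distance from $p$. Let $(T',g')$ be a flat $(n-4)$-torus, which is a point if $n=4$. Put
\[
g_0=g_3+dz^2+g',\qquad h_K=s(2g_T-dz^2),\qquad h_S=g_3-dz^2,\qquad m=\frac{3|T|}{8\pi}.
\]
The coefficients of all the tensors in this step are functions on $N$, so the period of $z$ plays no role. Set $\beta=1-\delta/2$. Fix $\nu>0$ such that
\begin{equation}\label{Nu}
(\tfrac12,\tfrac12,\tfrac12,0,\dots,0)-y\one\in\Co\qquad\text{for }0\le y\le\nu .
\end{equation}

\begin{lemma}\label{Linear}
There are constants $L\ge2$, $A>0$, $a_0$, $a_1$, a smooth function $\psi(s)$, and a smooth symmetric tensor $h$ on $\{|s|\le L+2\}\setminus\{p\}$ with the following properties.
\begin{enumerate}
\item[(i)] $\psi=0$ for $s\le-L-2$. For $-L-2<s\le L+2$ we have $\psi''>0$ and $0\le\psi'\le(2L+4)\psi''\le\nu$.
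\item[(ii)] $h=h_K-\psi g_0$ for $s\le-L$, and $h=h_K-\frac32s\,h_S-\psi g_0$ for $s\ge L$.
\item[(iii)] $h=(m/r+a_0)h_S-(Ar^\beta+a_1)g_0$ near $p$.
\item[(iv)] $\Pl h$ is $\delta$-positive for $s\ge-L-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\psi$ by requiring that it vanish for $s\le-L-2$, and that $\psi''$ be smooth, nondecreasing, positive for $s>-L-2$, and equal to $\nu/(4L)$ for $s\ge-L-1$. Then (i) holds.

Fourier expansion on $T$ gives a solution of $\Delta\Gamma=-4\pi\delta_p$ on $N$ such that $\Gamma+2\pi|s|/|T|$ decays exponentially as $|s|\to\infty$, with all derivatives. Near $p$ the difference $\Gamma-1/r$ is smooth. The function $v=m\Gamma-\frac34s$ is harmonic away from $p$, and it is exponentially asymptotic to $v_\infty=-\frac32\max(s,0)$. Using a cutoff of unit width, let $v_L$ equal $v$ for $|s|\le L-1$ and $v_\infty$ for $|s|\ge L$. Put
\[
h_1=h_K+v_Lh_S-\psi g_0 .
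\]
This tensor satisfies (ii). By Lemma \ref{Computations}(iii),
\[
\Pl h_1=\frac\nu{4L}\,ds^2+O(e^{-cL})\qquad\text{for }s\ge-L-1,
\]
and the error vanishes for $|s|\le L-1$. As $ds^2$ is $\delta$-positive, we can fix $L$ so large that $h_1$ satisfies (iv).

It remains to arrange (iii). Let $\theta$ be a smooth cutoff which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Let $r_0<1$ be less than the injectivity radius of $N$, and put
\[
h_2=h_1-A\,\theta(r/r_0)\,r^\beta g_0 .
\]
For small $A>0$, property (iv) persists where $r\ge r_0/2$. The eigenvalues of $\nabla^2r^\beta$ are $\beta r^{\beta-2}(\beta-1,1,1,0,\dots,0)$. So for $r\le r_0/2$ we have
\begin{equation}\label{Room}
\Pl h_2+\delta(\tr\Pl h_2)g_0\ge\tfrac12A\beta\delta\,r^{\beta-2}g_0 .
\end{equation}
The tensor $\hat h=h_1-(m/r)h_S$ is smooth near $p$, and its value at $p$ has the form $\hat h(p)=a_0h_S-a_1g_0$. For $r_1<r_0/2$ put
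\[
h=h_2-\theta(r/r_1)\bigl(\hat h-\hat h(p)\bigr).
\]
Then (iii) holds for $r\le r_1/2$. The difference $\Pl h-\Pl h_2$ is supported in $\{r\le r_1\}$ and is $O(r_1^{-1})$. Since $\beta<1$, it is dominated by the right side of \eqref{Room} when $r_1$ is small. So (iv) holds as well.
\end{proof}

\subsubsection{Surgery}
All the data of Lemma \ref{Linear} are now fixed. For a large integer $j$ let
\[
t_j=\Bigl(\frac{\ell j^2}{|T|}\Bigr)^{3/2},\qquad d_j=\frac{t_j^{2/3}}j,\qquad\eta=\frac{d_j}{3t_j}.
\]
Thus $\eta$ is a constant multiple of $j^{-2}$. Consider the Ricci-flat metric $g_c=d_j^{-2}g_*+g'$ on $M_*\times T'$, and the coordinates
\[
s=\frac{t-t_j}{d_j},\qquad z=\frac{t_j^{-1/3}x}{d_j}.
\]
By the choice of $t_j$, the period of $z$ is $\ell j/t_j=8\pi m\eta$. The torus $(T,j^2g_T)$ is a $j^2$-fold Riemannian covering of $(T,g_T)$. Through this covering we lift $g_T$, $g_0$, $h$, $r$ and the other objects of the previous step to the slab $\{|s|\le L+2\}$, keeping their names. The point $p$ has $j^2$ lifts. Since $t/t_j=1+3\eta s$, formula \eqref{Kasner} gives
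\[
g_c=g_0+2\eta h_K+O(\eta^2)
\]
on the slab. Here and below, errors in metrics are measured in $C^2(g_0)$, and they are uniform in $j$.

Fix $r_2>0$ so that Lemma \ref{Linear}(iii) holds for $r\le2r_2$. We build $\Omega$ from three pieces.

\emph{The inner piece} is the compact part $\{s\le-L\}$ of $M_*\times T'$, with the metric $g_1=e^{-2\eta\psi}g_c$. It is Ricci-flat for $s\le-L-2$. On the slab the Hessian of $s$ with respect to $g_c$ is $O(\eta)$. Hence Lemma \ref{Computations}(i) and Lemma \ref{Linear}(i) show that, for $-L-2<s\le-L$, the Schouten tensor of $g_1$ is
\[
\eta\psi''\bigl(ds^2+O(\eta)\bigr).
\]
This is $\delta$-positive for large $j$. For $-L-1\le s\le-L$ we have $g_1=g_0+2\eta h+O(\eta^2)$.

\emph{The middle piece} is $\{-L-1\le s\le L+2,\ r\ge r_2\}$, with the metric $g_2=g_0+2\eta h$.

\emph{The caps} replace the sets $\{r\le2r_2\}$ around the lifts of $p$. Write the flat product metric $g_0+2\eta(a_0h_S-a_1g_0)$ as $\bar g_3+d\bar z^2+\bar g'$. Let $\bar r$ be the $\bar g_3$-distance from $p$, and let $8\pi\bar m$ be the period of $\bar z$. Then $\bar r=(1+O(\eta))r$ and $\bar m=m\eta+O(\eta^2)$. For $\bar r\ge\bar m/2$ consider the Riemannian Schwarzschild metric
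\begin{align*}
g_S&=\Bigl(1+\frac{\bar m}{2\bar r}\Bigr)^4\bar g_3+\Bigl(\frac{2\bar r-\bar m}{2\bar r+\bar m}\Bigr)^2d\bar z^2\\
&=f^{-1}d\varrho^2+f\,d\bar z^2+\varrho^2g_{S^2},
\end{align*}
where $\varrho=\bar r(1+\bar m/(2\bar r))^2$ and $f=1-2\bar m/\varrho$. It is Ricci-flat. Because $\bar z$ has period $8\pi\bar m$, collapsing the $\bar z$-circles at $\bar r=\bar m/2$ turns it into a smooth metric on $D^2\times S^2$, on which $\varrho$ is a smooth positive function. The cap is $D^2\times S^2\times T'$ with the metric
\[
g_{\mathrm{cap}}=e^{-2\eta A\varrho^\beta}(g_S+\bar g').
\]
With respect to $g_S+\bar g'$, the Hessian of $\varrho^\beta$ has eigenvalues
\[
\beta\varrho^{\beta-2}\Bigl((\beta-1)f+\frac{\bar m}\varrho,\ \frac{\bar m}\varrho,\ f,\ f,\ 0,\dots,0\Bigr).
\]
The entries in the bracket are at least $-\delta/2$, and their sum is $1+\beta f\ge1$. By Lemma \ref{Computations}(i), the Schouten tensor of $g_{\mathrm{cap}}$ is
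\[
\eta A\bigl(\nabla^2\varrho^\beta+O(\eta\varrho^{2\beta-2})\bigr).
\]
As $\varrho$ is bounded above uniformly in $j$, this is $\delta$-positive on the whole cap for large $j$. For $r_2\le r\le2r_2$, expanding in $\eta$ and using Lemma \ref{Linear}(iii), we find $g_{\mathrm{cap}}=g_0+2\eta h+O(\eta^2)$.

We join the three metrics on the overlaps $\{-L-1\le s\le-L\}$ and $\{r_2\le r\le2r_2\}$, by cutoff functions of $s$ and of $r$ that do not depend on $j$. This defines a compact connected Riemannian manifold $\Omega$ with boundary $\{s=L+2\}$. On the middle piece its metric is $g_0+2\eta h+O(\eta^2)$, so its Schouten tensor is $\eta\,\Pl h+O(\eta^2)$. There $\Pl h$ takes values in a fixed compact subset of the $\delta$-positive cone, by Lemma \ref{Linear}(iv). This proves (i) for large $j$, with $P$ $\delta$-positive near $\partial\Omega$.

Finally, for $s\ge L$ the metric of $\Omega$ is
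\[
\bigl(1-\eta(3s+2\psi)\bigr)ds^2+\bigl(1+\eta(s-2\psi)\bigr)(g_T+dz^2)+(1-2\eta\psi)g' .
\]
It has the form required in (ii). The principal curvatures of the level sets of $s$ are
\[
\eta\bigl((\tfrac12,\tfrac12,\tfrac12,0,\dots,0)-\psi'\one+O(\eta)\bigr).
\]
By \eqref{Nu} and Lemma \ref{Linear}(i), they lie in $\Co$ for large $j$. \qed

\subsection{Proof of the computational lemma}\label{Last}
Part (i) is the standard conformal transformation law.

For (ii), let $dt=V\,d\tau$ and denote $d/dt$ by a dot. The curvature operator is diagonal in the coordinate frame, with sectional curvatures $-\dot\alpha_i\dot\alpha_l$ and $-\ddot\alpha_i-\dot\alpha_i^2$. Put $H=\sum_i\dot\alpha_i=\dot V/V$. Then
\begin{align*}
\Ric_{ii}&=-\ddot\alpha_i-H\dot\alpha_i=-V^{-2}k_i',\\
\Ric_{tt}&=-\sum_i(\ddot\alpha_i+\dot\alpha_i^2)=\sum_i\Ric_{ii}+H^2-|\dot\alpha|^2 .
\end{align*}
Since $\dot\alpha=k/V$, both assertions follow.

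For (iii), the derivative of the Ricci tensor of $g_0+2\eta h$ at $\eta=0$ is
\[
-\Delta h_{il}-\partial_i\partial_l\tr h+\partial_i(\divv h)_l+\partial_l(\divv h)_i ,
\]
and $\Pl h$ is a fixed linear function of this tensor. If $h=v(g_3-dz^2)$, with $v$ a function of the first factor, then $\tr h=2v$ and $\divv h=dv$. The expression reduces to $-(\Delta v)(g_3-dz^2)$, which vanishes for harmonic $v$. The formula for $\Pl(-vg_0)$ follows from (i).

For (iv), let $S=\nabla^2u=E+bP$. We have $\Delta u=b\sigma+\kappa|X|^2$, and therefore
\[
Z=e^{-u}\bigl(SX-(\Delta u)X+2b\,GX+\mu|X|^2X\bigr).
\]
Bochner's formula, the identity \eqref{Bianchi} and the Leibniz rule give, in this order,
\begin{align*}
e^u\divv\bigl(e^{-u}(SX-(\Delta u)X)\bigr)&=|S|^2-(\Delta u)^2+\Ric(X,X)+|X|^2\Delta u-S(X,X),\\
e^u\divv\bigl(e^{-u}b\,GX\bigr)&=b\sigma\Delta u-b\langle P,S\rangle+G(X,\nabla b)-b\,G(X,X),\\
e^u\divv\bigl(e^{-u}|X|^2X\bigr)&=2S(X,X)+|X|^2\Delta u-|X|^4 .
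\end{align*}
We add these with coefficients $1$, $2$ and $\mu$. Completing squares,
\begin{align*}
|S|^2-2b\langle P,S\rangle&=|E|^2-b^2|P|^2,\\
2b\sigma\Delta u-(\Delta u)^2&=b^2\sigma^2-\kappa^2|X|^4 .
\end{align*}
Apart from $\Ric(X,X)+2G(X,\nabla b)$, the remaining terms are
\begin{multline*}
(1+\mu)|X|^2\Delta u+(2\mu-1)S(X,X)-2b\,G(X,X)-\mu|X|^4\\
=(2\mu-1)E(X,X)+\bigl((1+\mu)\kappa-\mu\bigr)|X|^4\\
+(2\mu+1)bP(X,X)-(1-\mu)b\sigma|X|^2 .
\end{multline*}
The sum is \eqref{Identity}. \qed

\end{document}
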